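\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{const}[thm]{Construction}

\newcommand{\f}{\mathbb{F}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\brho}{\bar{\rho}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BPn}{\mathrm{BP}\langle n\rangle}
\def\co{\colon\thinspace}

\DeclareMathOperator{\THH}{THH}
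\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TP}{TP}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\NK}{NK}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title{Chromatic redshift for smooth associative ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Algebraic K-theory raises the chromatic height of a commutative ring spectrum by one, but it need not do so for an associative ring spectrum. We prove a redshift theorem for associative ring spectra~$R$ that are smooth, finitely presented, or more generally of finite Hochschild dimension at height~$n\ge 1$. If some perfect $R$-module has nonzero rank in $K(n)_0\THH(R)$, then $\K(R)$ has nonzero $K(n+1)$-homology. If only $K(n)_*\THH(R)$ is nonzero, then the same conclusion holds for $\K(R[x])$. Both statements come from a comparison of adjacent heights: for connective~$R$, every class that the Dennis trace detects in $K(n)$-homology survives in the $K(n+1)$-localization of topological periodic cyclic homology. An example shows that the dimension hypothesis cannot be removed.
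\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
The redshift conjectures of Ausoni--Rognes~\cite{AR08} predict that algebraic K-theory carries a ring spectrum of height~$n$ to a spectrum of height~$n+1$.\footnote{Associative and commutative ring spectra are $\bE_1$ and $\bE_\infty$~ring spectra, respectively.} Here the height of a spectrum~$X$ is the largest~$n$ such that $K(n)_*X\ne 0$, at a fixed prime~$p$. The upper bound on the height of $\K(R)$ holds for every associative ring spectrum~$R$, by work of Land--Mathew--Meier--Tamme~\cite{LMMT24} and Clausen--Mathew--Naumann--Noel~\cite{CMNN24}. The lower bound, $K(n+1)_*\K(R)\ne 0$, was proved for commutative ring spectra by Burklund--Schlank--Yuan~\cite{BSY22}, building on~\cite{Yua21}.

For associative ring spectra the lower bound is false in general, since an Eilenberg swindle can force $\K(R)=0$. Hahn--Wilson~\cite[Question~1.0.9]{HW22} and Angelini-Knoll--Hahn--Wilson~\cite[Sec.~1.1]{AKHW24} ask which ring spectra satisfy it. It is known for $\ell/p$~\cite{AR12}, for $\BPn$~\cite{HW22}, for certain root adjunctions~\cite{ABM22}, and for Morava K-theory~\cite{AKHW24}, by arguments that depend on the ring at hand. In their study of the Thom spectra~$y(n)$, Angelini-Knoll--Quigley~\cite{AKQ25} identify two obstacles to a general argument. The trace invariants $\THH(R)$, $\TC^-(R)$, $\TP(R)$, and~$\TC(R)$ carry no multiplication, and the groups $\pi_*R$ are usually out of reach. They propose to argue from the homology of~$R$ instead. In this paper, we prove a general redshift theorem whose hypotheses are of this homological kind.

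We say that $R$ has \emph{finite Hochschild dimension at height~$n$} if the bimodule $K(n)\otimes R$ lies in the thick subcategory generated by the bimodules $R\otimes Z\otimes R$, where $Z$ ranges over all spectra. Every smooth or finitely presented associative ring spectrum has this property at all heights. So does every Thom spectrum of a loop map on the loop space of a finite-dimensional complex, for instance~$y(n)$. At height~$n$, the property also holds for smooth algebras over Lubin--Tate theory~$E_n$, and whenever $K(n)_*R$ has finite projective dimension over $K(n)_*(R\otimes R^{\mathrm{op}})$. See Proposition~\ref{prop:examples}.

The \emph{rank} of a perfect $R$-module is the image of its class under the Dennis trace $\K_0(R)\to \pi_0\THH(R)$. The rank of~$R$ itself is the unit $\bS\to \THH(R)$. We prove:

\begin{thmx}[Theorem~\ref{thm:redshift}]\label{thmA}
Let $n\ge 1$, and let $R$ be an associative ring spectrum of finite Hochschild dimension at height~$n$.
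\begin{enumerate}
\item If the rank of some perfect $R$-module has nonzero image in $K(n)_0\THH(R)$, then $K(n+1)_*\K(R)\ne 0$.
\item If $K(n)_*\THH(R)\ne 0$, then $K(n+1)_*\K(R[x])\ne 0$. In fact, the summand $\NK(R)$ has nonzero $K(n+1)$-homology.
\end{enumerate}
If moreover $R$ has height~$n$, then $\K(R)$ in the first case, and $\K(R[x])$ in the second, has height exactly~$n+1$.
\end{thmx}

Both parts fail without the dimension hypothesis (Proposition~\ref{prop:sharp}). The first part applies to rings that admit no map to any $\bE_2$~ring spectrum for which redshift holds (Remark~\ref{rem:no-comparison}). The second part gives redshift for every $\bE_2$~ring spectrum that acts centrally on such an~$R$, including the topological Hochschild cohomology of~$R$ (Corollary~\ref{cor:E2}). It also shows that the failure of $\mathbb{A}^1$-invariance for $K(n+1)$-local K-theory, found for commutative ring spectra in~\cite{BHLS23}, occurs for every smooth ring spectrum with $K(n)_*\THH(R)\neq 0$.

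Theorem~\ref{thmA} follows from a comparison between heights $n$ and~$n+1$, which also determines a lower bound for the chromatic complexity of $\TC^-$ and~$\TP$.

\begin{thmx}[Theorem~\ref{thm:detection}]\label{thmB}
Let $n\ge 1$, and let $R$ be a connective associative ring spectrum of finite Hochschild dimension at height~$n$. If a class in $K(n)_*\TC(R)$ has nonzero image in $K(n)_*\THH(R)$, then it has nonzero image in $K(n)_*L_{K(n+1)}\TP(R)$.

In particular, if the Dennis trace $K(n)_*\K(R)\to K(n)_*\THH(R)$ is nonzero, then $\K(R)$, $\TC(R)$, $\TC^-(R)$, and~$\TP(R)$ all have nonzero $K(n+1)$-homology.
\end{thmx}

This statement concerns the Morava K-theory of the spectrum $\TP(R)$ itself, and not the continuous variant computed in~\cite{AKQ25}.

The proof has three steps. First, a nonzero class in $K(n)_*\THH(R)$ is detected by a map $\THH(R)\to K(n)$. Finite Hochschild dimension lets us clear denominators, and we obtain a map to $\THH(\BPn)$ with coefficients that sends the class to a power of~$v_n$. Second, we lift this map to a map of genuine $C_{p^k}$-spectra for every~$k$. The lift requires a twist by a multiple of the reduced regular representation, and the main point is that the multiple does not depend on~$k$. Third, we construct a valuation on a $C_{p^k}$-Tate construction for which $v_{n+1}$ has valuation one, $v_n$ has valuation at least~$k$, and the Euler class of the twist is controlled by~$v_n$. If the class vanished $K(n+1)$-locally, a fixed power of~$v_{n+1}$ would have valuation at least~$k$ for every~$k$.

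\begin{rem}
The only computational input is Hahn--Wilson's calculation of $\THH(\BPn/\MU)^{h\bT}$~\cite{HW22}. Several ideas are borrowed from elsewhere. The use of Tate constructions to produce redshift appears in work of Yuan~\cite{Yua21}. Inverting Euler classes to isolate torsion points of exact order~$p^k$ goes back to Hopkins--Kuhn--Ravenel~\cite{HKR00}, and our analysis of the $p$-series is in the spirit of Greenlees--Sadofsky~\cite{GS96} and Hahn~\cite{Hah16}. The equivariant Hochschild construction with coefficients is due to Lindenstrauss--McCarthy~\cite{LM12}. At height zero, the closest relatives of Theorem~\ref{thmB} are Mathew's work on $K(1)$-local TR~\cite{Mat21} and the noncommutative $p$-adic comparison conjectured by Petrov--Vologodsky~\cite{PV19}.
\end{rem}

\begin{rem}
Theorem~\ref{thmA} gives sufficient conditions for redshift, not a characterization. It says nothing about $\K(R)$ itself when the trace hypothesis fails, so it does not replace the computation of~\cite{AKHW24}. We also do not settle redshift for arbitrary $\bE_2$~ring spectra. See Ramzi~\cite{Ram26} for that question, and for the failure of redshift for rigid symmetric monoidal categories.
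\end{rem}

\subsection{Outline}
Section~\ref{Sec:Dim} introduces finite Hochschild dimension, gives examples, and constructs connective models over~$\BPn$. Section~\ref{Sec:THH} carries out the first two steps above. Its main result is the uniform lifting statement, Proposition~\ref{prop:lifting}.

Section~\ref{Sec:Tate} constructs the valuations and is independent of the preceding sections. Section~\ref{Sec:Main} proves the main theorems and gives the counterexample in infinite dimension.

\subsection{Conventions}\label{conventions}
Fix a prime~$p$ and an integer $n\ge 1$. From now on, a \emph{ring} is an $\bE_1$~ring spectrum. We write $\K$ for nonconnective algebraic K-theory, $R[x]=R\otimes\Sigma^\infty_+\mathbb{N}$, and $\NK(R)=\fib(\K(R[x])\to \K(R))$. The spectra $\TC$, $\TC^-$, and~$\TP$ are $p$-completed. The circle group is~$\bT$, and $G_k\subset\bT$ is its subgroup of order~$p^k$. A spectrum is \emph{bounded} if it has only finitely many nonzero homotopy groups.

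We write $\MU$ for $p$-local complex cobordism. Let $B=\BPn$ be the $\bE_3$-$\MU$-algebra of~\cite{HW22}, and let $v_0=p,v_1,v_2,\ldots\in\pi_*\MU$ be the generators used there, so that $\pi_*B=\z_{(p)}[v_1,\ldots,v_n]$. Put $d=|v_n|=2p^n-2$ and $I_h=(v_0,\ldots,v_{h-1})$. Recall that $v_h$ is invariant modulo~$I_h$. We set
\[
E=B[v_n^{-1}],\qquad P=\MU/I_n,\qquad k(n)=B\otimes_{\MU}P .
\]
The $\MU$-module~$P$ is finite and has a unital, homotopy associative product~\cite{Str99}. We use $k(n)[v_n^{-1}]$ as our model for~$K(n)$. All forms of Morava K-theory have the same underlying spectrum~\cite[Prop.~1.8]{HS98}.

We use the following form of \emph{purity}~\cite{LMMT24,CMNN24}. For $m\ge 2$, a map of rings that is a $T(m-1)\oplus T(m)$-equivalence induces a $T(m)$-equivalence, and hence a $K(m)$-equivalence, on K-theory. Here $T(m)$ is the telescope of a $v_m$ self-map. In particular, $\K(\tau_{\ge 0}R)\to\K(R)$ is a $K(n+1)$-equivalence. A ring is $T(m)$-acyclic if and only if it is $K(m)$-acyclic~\cite[Lem.~2.3]{LMMT24}. Thus if $R$ has height~$n$, then $K(m)_*\K(R)=0$ for $m\ge n+2$.

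\section{Ring spectra of finite Hochschild dimension}\label{Sec:Dim}
In this section, we introduce the rings to which our theorems apply. Examples are given in Section~\ref{SS:examples}. In Section~\ref{SS:models}, we convert the dimension hypothesis into a bound on the degrees of cells over~$B$.

\subsection{Definition and examples}\label{SS:examples}

\begin{defin}
An $R$-bimodule is \emph{finitely induced} if it lies in the thick subcategory generated by the bimodules $R\otimes Z\otimes R$, for all spectra~$Z$. The ring~$R$ has \emph{finite Hochschild dimension at height~$n$} if the bimodule $K(n)\otimes R$ is finitely induced.
\end{defin}

Finitely induced bimodules are preserved by tensoring with a spectrum and by two-sided base change along a ring map. In particular, if the bimodule~$R$ is finitely induced, then $R$ has finite Hochschild dimension at every height.

\begin{lem}\label{lem:closure}
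The class of rings of finite Hochschild dimension at height~$n$ is closed under tensor products, connective covers, and Morita equivalence.
\end{lem}
\begin{proof}
The bimodule $K(n)\otimes R\otimes R'$ is a retract of $(K(n)\otimes R)\otimes(K(n)\otimes R')$, and an external tensor product of finitely induced bimodules is finitely induced. This treats tensor products.

Next, $K(n)\otimes R$ is a retract of $K(n)\otimes K(n)\otimes R$. If it is finitely induced, it therefore lies in the thick subcategory generated by the bimodules $R\otimes (K(n)\otimes Z)\otimes R$. Neither these nor $K(n)\otimes R$ change when $R$ is replaced by $\tau_{\ge 0}R$.

Finally, a Morita equivalence between $R$ and~$R'$ induces an equivalence of bimodule categories that preserves the diagonal bimodule and commutes with tensoring by spectra. It sends $R\otimes R$ to a compact object, which lies in the thick subcategory generated by $R'\otimes R'$.
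\end{proof}

Write $\Free(Z)=\bigoplus_{m\ge 0}Z^{\otimes m}$ for the free ring on a spectrum~$Z$, with its augmentation $\Free(Z)\to \bS$.

\begin{prop}\label{prop:examples}
A ring~$R$ has finite Hochschild dimension at height~$n$ in each of the following cases.
\begin{enumerate}[(a)]
\item It is smooth, that is, compact as a bimodule over itself.
\item It is a retract of a ring obtained from~$\bS$ by finitely many pushouts along maps $\Free(Z)\to\bS$, for arbitrary spectra~$Z$. This includes all finitely presented rings.
\item It is the Thom spectrum of a loop map $\Omega X\to B\GL_1\bS$, where $X$ is a connected finite-dimensional CW complex.
\item For some $\bE_1$~ring structure on~$K(n)$, the module $K(n)_*R$ has finite projective dimension over $K(n)_*(R\otimes R^{\mathrm{op}})$.
\item It is a smooth algebra over a Lubin--Tate theory~$E_n$ whose residue field is algebraic over~$\f_p$.
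\end{enumerate}
\end{prop}
\begin{proof}
Case (a) is immediate. For (b), the bimodule $\Omega_R=\fib(R\otimes R\to R)$ is the $\bE_1$~cotangent complex~\cite[Thm.~7.3.5.1]{Lur17}. If $R'$ is the pushout of~$R$ along $\Free(Z)\to\bS$, there is a cofiber sequence
\[
R'\otimes Z\otimes R'\longrightarrow R'\otimes_R\Omega_R\otimes_R R'\longrightarrow \Omega_{R'} .
\]
If $R$ is a retract of~$R'$, then $\Omega_R$ is a retract of the base change of~$\Omega_{R'}$. By induction, $\Omega_R$ is finitely induced, and hence so is~$R$.

For (c), spaces with a two-sided action of~$\Omega X$ are equivalent to spaces over $X\times X$. Under this equivalence, $\Omega X$ corresponds to the diagonal and $\Omega X\times\Omega X$ corresponds to a point. Thus $\Omega X$ is the colimit of an $X$-indexed diagram of free two-sided $\Omega X$-spaces on one generator. The Thom spectrum functor is monoidal and preserves colimits~\cite{ABG18}, so $R$ is the colimit of an $X$-indexed diagram of bimodules equivalent to $R\otimes R$. Now filter~$X$ by skeleta.

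For (d), realizing a finite projective resolution shows that $K(n)\otimes R$ lies in the thick subcategory generated by sums of shifts of $K(n)\otimes R\otimes R^{\mathrm{op}}$. Such sums have the form $R\otimes Z\otimes R$.

For (e), give $K(n)$ an $\bE_1$-$\MU$-algebra structure~\cite{Ang08}. The ring $K(n)_*E_n$ is a countable filtered colimit of finite \'etale $K(n)_*$-algebras. The kernel of its multiplication map is generated by countably many idempotents, so it is projective. Thus (d) applies to~$E_n$. If $R$ is smooth over~$E_n$, then $K(n)\otimes R$ lies in the thick subcategory generated by $R\otimes_{E_n}(K(n)\otimes E_n)\otimes_{E_n}R$, which is finitely induced.
\end{proof}

\subsection{Connective models over $\BPn$}\label{SS:models}
Let $\cV$ be the $\infty$-category of left $B$-modules. It is $\bE_2$-monoidal under~$\otimes_B$. For an algebra~$r$ in~$\cV$, an \emph{$r$-bimodule} will always mean a bimodule in~$\cV$. The category~$\cV$ acts on $r$-bimodules, so multiplication by~$v_n$ is a natural map of $r$-bimodules.

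\begin{defin}
A left module over a ring~$S$ has \emph{finite amplitude} if it lies in the thick subcategory generated by the modules $\bigoplus_I S$, for all sets~$I$. An $r$-bimodule has \emph{finite amplitude} if it lies in the thick subcategory generated by the bimodules $\bigoplus_I r\otimes_B r$.
\end{defin}

Thus we allow any number of cells, but only in a bounded range of degrees.

\begin{lem}\label{lem:amplitude}
Let $L$ be the connective cover of a $B$-module on which $v_n$ acts invertibly. Then $L/v_n$ is bounded and $L$ has finite amplitude.
\end{lem}
\begin{proof}
The homotopy of $L/v_n$ lies in degrees $0,\ldots,d-1$. Since $\z_{(p)}=B/(v_1,\ldots,v_n)$ lies in the thick subcategory generated by $B/v_n$, the homotopy of $\z_{(p)}\otimes_BL$ lies in degrees $0,\ldots,b$ for some~$b$. For a discrete $\z_{(p)}$-module~$\pi$, the spectrum
\[
\map_B(L,\Sigma^j\pi)\simeq\map_{\z_{(p)}}(\z_{(p)}\otimes_BL,\Sigma^j\pi)
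\]
is therefore $(j-b-1)$-connective. By passing up the Postnikov tower, every map from~$L$ to a $(b+2)$-connective $B$-module is null. Attaching cells gives a map $L'\to L$ with $(b+2)$-connective cofiber, where $L'$ has cells in degrees $0,\ldots,b+1$. It follows that $L$ is a retract of~$L'$.
\end{proof}

\begin{const}\label{const:r}
For a connective ring~$R$ and an $R$-bimodule~$N$, put
\[
r=\tau_{\ge 0}(E\otimes R),\qquad N^\sharp=\tau_{\ge 0}(E\otimes N).
\]
Inverting~$v_n$ and taking connective covers are lax monoidal functors on~$\cV$. Hence $r$ is an algebra in~$\cV$ and $N^\sharp$ is an $r$-bimodule. Since $R$ is connective, there is a ring map $R\to r$.
\end{const}

\begin{prop}\label{prop:factor}
If $N$ is finitely induced, then there are an integer $s\ge 0$ and an $r$-bimodule~$M$ of finite amplitude such that $v_n^s$ factors as
\[
N^\sharp\longrightarrow M\longrightarrow\Sigma^{-sd}N^\sharp .
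\]
\end{prop}
\begin{proof}
Let $\mathcal{S}$ be the class of $r$-bimodules on which some power of~$v_n$ factors through a bimodule of finite amplitude. Equivalently, $v_n$ acts nilpotently on them in the Verdier quotient by the bimodules of finite amplitude. Thus $\mathcal{S}$ is thick. It contains every bounded bimodule, since a high power of~$v_n$ is null on such a bimodule for connectivity reasons.

Given a cofiber sequence $N_1\to N_2\to N_3$ of $R$-bimodules, the map $\cofib(N_1^\sharp\to N_2^\sharp)\to N_3^\sharp$ has bounded cofiber. So the $R$-bimodules~$N$ with $N^\sharp\in\mathcal{S}$ form a thick subcategory, and we may assume that $N=R\otimes Z\otimes R$.

Let $L=\tau_{\ge 0}(E\otimes Z)$. By Lemma~\ref{lem:amplitude}, the bimodule $r\otimes_BL\otimes_Br$ has finite amplitude. It suffices to show that the cofiber~$C$ of the natural map
\[
r\otimes_BL\otimes_Br\longrightarrow N^\sharp
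\]
is bounded. It is connective, and $C[v_n^{-1}]=0$. By Lemma~\ref{lem:amplitude}, the modules $N^\sharp/v_n$ and $r/v_n$ are bounded and $L\otimes_Br$ has finite amplitude over~$B$. Hence $(r/v_n)\otimes_BL\otimes_Br$ is bounded, and so is $C/v_n$. Therefore $v_n$ acts bijectively on $\pi_*C$ in large degrees. Since $C[v_n^{-1}]=0$, these groups vanish.
\end{proof}

\section{Topological Hochschild homology with coefficients}\label{Sec:THH}
In this section, we turn a nonzero class in $K(n)_*\THH(R)$ into a sequence of equivariant maps out of $\THH(R)$. After recalling the equivariant Hochschild construction in Section~\ref{SS:cyclic}, we construct a nonequivariant map in Section~\ref{SS:denominators} and lift it in Section~\ref{SS:lifting}.

\subsection{The equivariant cyclic bar construction}\label{SS:cyclic}
A \emph{pair} $(R,M)$ consists of a ring~$R$ and an $R$-bimodule~$M$. Pairs form a symmetric monoidal $\infty$-category under the tensor product of spectra.

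\begin{const}[{\cite{LM12,ABGHLM18,CLMPZ20}}]\label{const:THHk}
For $k\ge 1$, let $\THH^{(k)}(R;M)$ be the genuine $G_k$-spectrum obtained by realizing the simplicial object
\[
[j]\longmapsto N_e^{G_k}(M\otimes R^{\otimes j}),
\]
where $N_e^{G_k}$ is the norm of~\cite{HHR16}. The $p^k$ copies of~$M$ are placed around a circle with $j$ copies of~$R$ between consecutive ones, and the face maps multiply neighboring factors. We use the following standard properties.
\begin{enumerate}[(i)]
\item The functor $\THH^{(k)}$ is symmetric monoidal on pairs, and $\THH^{(k)}(\bS;Z)=N_e^{G_k}Z$.
\item For $H\subset G_k$ of index~$j$, the underlying spectrum of $\Phi^H\THH^{(k)}(R;M)$ is naturally equivalent to $\THH(R;M^{\otimes_Rj})$. For $H=G_k$, this equivalence is symmetric monoidal.
\item The spectrum $\THH^{(k)}(R;R)$ is the genuine $G_k$-spectrum underlying $\THH(R)$, and the equivalences in (ii) are its cyclotomic structure.
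\end{enumerate}
Indeed, (i) and (ii) hold in each simplicial degree, by the monoidality of the norm and of its diagonal equivalence, and (iii) is edgewise subdivision. See~\cite{DMPSW19} for the comparison with other models of the cyclotomic structure.
\end{const}

Put
\[
A=\THH(B),\qquad A_k=\THH^{(k)}(B;B).
\]
Since $\cV$ is $\bE_2$-monoidal, pairs in~$\cV$ form a monoidal $\infty$-category with unit $(B,B)$, and the forgetful functor to pairs in spectra is lax monoidal. By~(i), $A_k$ is an algebra in genuine $G_k$-spectra, and $\THH^{(k)}(r;M)$ is a left $A_k$-module, naturally in the pair $(r,M)$ in~$\cV$. Its $G_k$-geometric fixed points are the left $A$-module $\THH(r;M)$. For a spectrum~$Z$, property~(i) also gives an equivalence of $A_k$-modules
\begin{equation}\label{eq:norm}
\THH^{(k)}(r;M\otimes Z)\simeq\THH^{(k)}(r;M)\otimes N_e^{G_k}Z .
\end{equation}

\begin{lem}\label{lem:cyclic}
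Let $r$ be an algebra in~$\cV$ and let $L$ be a left $r$-module in~$\cV$. The map of pairs $(B,L)\to(r,L\otimes_Br)$ induces an equivalence of $A_k$-modules
\[
\THH^{(k)}(B;L)\simeq\THH^{(k)}(r;L\otimes_Br)
\]
and an equivalence of $A$-modules $\THH(B;L)\simeq\THH(r;L\otimes_Br)$.
\end{lem}
\begin{proof}
On geometric fixed points for the subgroup of index~$j$, the map is
\[
\THH(B;L^{\otimes_Bj})\longrightarrow\THH(r;L^{\otimes_Bj}\otimes_Br).
\]
This is the cyclic invariance equivalence for the $(r,B)$-bimodule $L^{\otimes_Bj}$.
\end{proof}

\subsection{Clearing denominators}\label{SS:denominators}
Let $\bar{A}$ be the left $A$-module $A\otimes_Bk(n)$. The following lemma is well known, and its proof follows McClure--Staffeldt~\cite{MS93}.

\begin{lem}\label{lem:etale}
The map $B\to A$ is a $K(n)$-equivalence, and $K(n)\to\bar{A}[v_n^{-1}]$ is an equivalence.
\end{lem}
\begin{proof}
The map $B\to E$ is a $K(n)$-equivalence and $E$ is Landweber exact. So applying $K(n)_*$ to the cyclic bar construction of~$B$ gives the cyclic bar construction of the commutative $K(n)_*$-algebra
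\[
K(n)_*\otimes_{\MU_*}\MU_*\MU\otimes_{\MU_*}E_* .
\]
This algebra classifies strict isomorphisms between two formal group laws of height exactly~$n$, so it is a filtered colimit of finite \'etale $K(n)_*$-algebras. Its higher Hochschild homology vanishes, which proves the first claim. The cofiber~$C$ of $B\to A$ is thus $K(n)$-acyclic. The bar construction shows that $C\otimes_BK(n)=0$, which proves the second.
\end{proof}

\begin{lem}\label{lem:compact}
If $X$ is an $A$-module of finite amplitude, then
\[
\colim_f\ \map_A(X,\Sigma^{-fd}\bar{A})\longrightarrow\map_A(X,\bar{A}[v_n^{-1}])
\]
is an equivalence, where the colimit is taken along~$v_n$.
\end{lem}
\begin{proof}
Both sides are exact in~$X$, so we may take $X=\bigoplus_IA$. On~$\pi_i$ the map is then
\[
\colim_f\prod_I\pi_{i+fd}\bar{A}\longrightarrow\prod_I\colim_f\pi_{i+fd}\bar{A}.
\]
Each group $\pi_{i+fd}\bar{A}$ is finite, because $A$ has finite type over~$\z_{(p)}$ and $n\ge 1$. Their colimit is finite by Lemma~\ref{lem:etale}. Hence some term surjects onto the colimit, and the kernel of the map from any term to the colimit dies at a finite stage. These two facts give surjectivity and injectivity.
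\end{proof}

\begin{prop}\label{prop:trace}
Let $R$ be a connective ring of finite Hochschild dimension at height~$n$, and let $r$ be as in Construction~\ref{const:r}. Let $F$ be a finite spectrum, and let $x_0\in\pi_0(F\otimes\THH(R))$ have nonzero image in $K(n)$-homology. Then there are an $r$-bimodule~$M$ of finite amplitude, a map of pairs $(R,R)\to(r,M)$, an integer $f\ge 0$, and an $A$-module map
\[
\lambda\co F\otimes\THH(r;M)\longrightarrow\Sigma^{-fd}A\otimes P
\]
that sends the image of~$x_0$ to $1\otimes v_n^f\in\pi_{fd}(A\otimes P)$.
\end{prop}
\begin{proof}
Let $N=K(n)\otimes R$. The unit $R\to N$ gives a map of pairs $(R,R)\to(r,N^\sharp)$. Compose it with the map $N^\sharp\to M$ of Proposition~\ref{prop:factor}. We write $x_0$ for all images of~$x_0$.

Since $\THH(R;N)=K(n)\otimes\THH(R)$ and $K(n)_*$ is a graded field, there is a map $F\otimes\THH(R;N)\to K(n)$ sending $x_0$ to~$1$. It extends to an $A$-module map
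\[
\lambda_0\co F\otimes\THH(B\otimes R;B\otimes N)\simeq A\otimes F\otimes\THH(R;N)\longrightarrow\bar{A}[v_n^{-1}] .
\]
Consider the maps of pairs in~$\cV$
\[
(B\otimes R,B\otimes N)\longrightarrow(E\otimes R,E\otimes N)\longleftarrow(r,N^\sharp)\overset{v_n^s}{\longrightarrow}(r,\Sigma^{-sd}N^\sharp).
\]
They are $K(n)$-equivalences in both entries, so they induce $K(n)$-equivalences of $A$-modules on $\THH$. The module $\bar{A}[v_n^{-1}]$ is $K(n)$-local by Lemma~\ref{lem:etale}, so $\map_A(-,\bar{A}[v_n^{-1}])$ inverts such maps. Transport~$\lambda_0$ along the zigzag, and restrict it along $M\to\Sigma^{-sd}N^\sharp$. The result is an $A$-module map
\[
\lambda_1\co F\otimes\THH(r;M)\longrightarrow\bar{A}[v_n^{-1}],\qquad\lambda_1(x_0)=1 .
\]

The source of~$\lambda_1$ has finite amplitude over~$A$. To see this, it is enough to treat $M=L\otimes_Br$ with $L=\bigoplus_Ir$. Then $\THH(r;M)\simeq\THH(B;L)$ by Lemma~\ref{lem:cyclic}, and $L$ has finite amplitude over~$B$ by Lemma~\ref{lem:amplitude}. By Lemma~\ref{lem:compact}, the map~$\lambda_1$ lifts to $\Sigma^{-fd}\bar{A}$ for some~$f$. After increasing~$f$, the lift sends $x_0$ to $v_n^f\in\pi_{fd}\bar{A}$.

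It remains to map $\bar{A}$ to $A\otimes P$. By invariance of~$I_n$, the class $v_i\otimes 1\in\pi_*(B\otimes P)$ vanishes for $i<n$. So the unit extends to $B$-module maps $B/v_i\to B\otimes P$. Multiplying these maps, using the product on~$P$, gives a unital $B$-module map $k(n)\to B\otimes P$. It sends $v_n^f$ to $v_n^f\otimes 1$, which equals $1\otimes v_n^f$ because $v_n$ is invariant modulo~$I_n$. Now apply $A\otimes_B-$ and compose.
\end{proof}

\subsection{Uniform equivariant lifts}\label{SS:lifting}
Let $\rho_k$ be the real regular representation of~$G_k$ and let $\brho_k=\rho_k-1$. We identify $\Phi^{G_k}S^{c\brho_k}$ with~$S^0$. Ordinary spectra are regarded as genuine $G_k$-spectra by inflation.

\begin{prop}\label{prop:lifting}
Let $r$ be as in Construction~\ref{const:r}, let $M$ be an $r$-bimodule of finite amplitude, and let $U$ be a bounded below spectrum. For every $A$-module map $\lambda\co\THH(r;M)\to A\otimes U$, there is an integer $c\ge 0$ with the following property. For every $k\ge 1$, there is a map of $A_k$-modules
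\[
\Lambda_k\co\THH^{(k)}(r;M)\longrightarrow A_k\otimes U\otimes S^{2c\brho_k}
\]
with $\Phi^{G_k}\Lambda_k\simeq\lambda$.
\end{prop}
\begin{proof}
We encode uniformity in~$k$ by a product, and then linearize in the bimodule. Let $\cP$ be the family of proper subgroups of~$G_k$. For an algebra~$S$ in~$\cV$ and $Z\in\{E\cP_+,S^0,\widetilde{E\cP}\}$, define a contravariant functor on $S$-bimodules by
\[
\Theta_S^Z(M)=\prod_{k\ge 1}\map_{A_k}\big(\THH^{(k)}(S;M),\,A_k\otimes U\otimes Z\big),
\]
where $\map_{A_k}$ is the spectrum of equivariant module maps. This functor preserves zero objects. Its linearization
\[
\partial\Theta_S^Z(M)=\colim_c\ \Omega^c\Theta_S^Z(\Sigma^{-c}M)
\]
is therefore an exact functor of~$M$, by~\cite[Thm.~6.1.1.10, Ex.~6.1.1.28]{Lur17} applied to the opposite of the category of bimodules. Since $N_e^{G_k}S^{-c}=S^{-c\rho_k}$, equation~\eqref{eq:norm} gives
\begin{equation}\label{eq:stage}
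\Omega^c\Theta_S^Z(\Sigma^{-c}M)\simeq\prod_{k\ge 1}\map_{A_k}\big(\THH^{(k)}(S;M),\,A_k\otimes U\otimes Z\otimes S^{c\brho_k}\big).
\end{equation}

We first show that $\partial\Theta_B^{E\cP_+}$ vanishes on $B$-modules of finite amplitude. By exactness, it suffices to consider $\bigoplus_IB$. By~\eqref{eq:norm},
\[
\THH^{(k)}(B;\textstyle\bigoplus_IB)\simeq A_k\otimes\Sigma^\infty_+\mathrm{Map}(G_k,I),
\]
and $\mathrm{Map}(G_k,I)$ is a discrete $G_k$-set. So~\eqref{eq:stage} is a product of genuine fixed point spectra of the $G_k$-spectra
\[
A_k\otimes U\otimes E\cP_+\otimes S^{c\brho_k}.
\]
Suppose that $U$ is $b$-connective. The geometric fixed points of this spectrum vanish at~$G_k$. At a proper subgroup~$H$ they are $(b+c)$-connective, because $\Phi^HA_k$ is connective and $\brho_k^H\ne 0$. Connectivity of genuine spectra can be checked on geometric fixed points, so all the genuine fixed points are $(b+c)$-connective. Hence~\eqref{eq:stage} is $(b+c)$-connective, and its colimit over~$c$ is zero.

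Now let $L=\bigoplus_Ir$. Lemma~\ref{lem:cyclic} is natural in the left $r$-module, so
\[
\partial\Theta_r^{E\cP_+}(L\otimes_Br)\simeq\partial\Theta_B^{E\cP_+}(L).
\]
This vanishes by Lemma~\ref{lem:amplitude} and the previous paragraph. By exactness, $\partial\Theta_r^{E\cP_+}(M)=0$ for every $r$-bimodule~$M$ of finite amplitude.

The isotropy separation sequence now shows that $\partial\Theta_r^{S^0}(M)\to\partial\Theta_r^{\widetilde{E\cP}}(M)$ is an equivalence. Taking geometric fixed points identifies
\[
\Theta_r^{\widetilde{E\cP}}(M)\simeq\prod_{k\ge 1}\map_A(\THH(r;M),A\otimes U).
\]
This functor is already exact, so it agrees with its linearization. The constant sequence $(\lambda)_{k\ge 1}$ therefore lifts to $\pi_0\partial\Theta_r^{S^0}(M)$. It then lifts to a finite stage of the colimit, which we may take to have even index~$2c$. By~\eqref{eq:stage}, such a lift is the required sequence~$(\Lambda_k)$.
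\end{proof}

\section{Valuations on Tate constructions}\label{Sec:Tate}
In this section, we study the target in which classes will be detected. It is the $\MU$-module with $\bT$-action
\[
Y=\THH(B/\MU)\otimes_{\MU}P .
\]
Our starting point is the following calculation.

\begin{thm}[{Hahn--Wilson~\cite[Thms.~E and~F]{HW22}}]\label{thm:HW}
The ring $\pi_*\THH(B/\MU)$ is polynomial over $\pi_*B$ on generators of even degree. One of them can be taken to be a class $\mu=\sigma^2v_{n+1}$ of degree~$2p^{n+1}$. There is an isomorphism of $\z_{(p)}[v_1,\ldots,v_n]$-algebras
\[
\pi_*\THH(B/\MU)^{h\bT}\cong(\pi_*\THH(B/\MU))[[t]],\qquad |t|=-2,
\]
under which the unit map from $\pi_*\MU^{h\bT}$ sends the complex orientation to~$t$ and sends $v_{n+1}$ to~$t\mu$.
\end{thm}

It follows that $\pi_*Y^{h\bT}$ is the quotient of this ring by~$I_n$. It is a graded power series ring over a polynomial $\f_p$-algebra, and in particular a domain.

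\subsection{The $p$-series}
Put $q=p^n$. For a homogeneous element $z\in\pi_*Y^{h\bT}[t^{-1}]$, define $\bar{z}\in\f_p[[a,b]]$ by the substitution
\[
v_n\mapsto a,\qquad\mu\mapsto b,\qquad t\mapsto 1,
\]
with all other polynomial generators sent to zero. This makes sense because the degree of~$z$ determines the power of~$t$ that multiplies each monomial $v_n^i\mu^j$. The assignment is multiplicative, additive in each degree, and satisfies $\bar{v}_{n+1}=b$.

Give $a$ weight $q-1$ and $b$ weight~$pq$. If $z\in\pi_{2l}Y^{h\bT}$ is divisible by~$t^s$, then every monomial of~$\bar{z}$ has weight at least $l+s$. In particular, the substitution preserves $t$-adically convergent sums in a fixed degree.

Write $[j](t)$ for the $j$-series of the universal formal group law, and put $X_i=\overline{[p^i](t)}$, so that $X_0=1$.

\begin{lem}\label{lem:pseries}
There are units $u_i,u_i'\in\f_p[[a,b]]$ such that
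\[
X_{i+1}=X_i^q\,\big(u_ia+u_i'\,b\,X_i^{pq-q}\big).
\]
If $j$ is prime to~$p$, then $\overline{[jp^i](t)}$ is a unit multiple of~$X_i$.
\end{lem}
\begin{proof}
Write $[p](t)=\sum_lc_lt^l$ with $c_l\in\pi_{2l-2}\MU$. Then $X_{i+1}=\sum_l\bar{c}_lX_i^l$, and the monomials of~$\bar{c}_l$ have weight at least $l-1$. Modulo~$I_h$, the $p$-series is a power series in~$t^{p^h}$ whose leading coefficient is a unit multiple of~$v_h$. We use this for $h=n$ and $h=n+1$.

We have $\bar{c}_l=0$ for $l<q$. For $l\ge q$, write $\bar{c}_l=a\alpha_l+b\beta_l$ with $\beta_l\in\f_p[[b]]$. The element~$\alpha_q$ is a unit. For $l>q$, the weight bound shows that $\alpha_l$ has no constant term. We have $\beta_l=0$ unless $pq$ divides~$l$, and $\beta_{pq}$ is a unit. For $l\ge 2pq$, the weight bound shows that $\beta_l$ has no constant term. So we may take
\[
u_i=\sum_{l\ge q}\alpha_lX_i^{l-q},\qquad u_i'=\sum_{l\ge pq}\beta_lX_i^{l-pq}.
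\]
For the last claim, the coefficient of~$t$ in $[j](t)$ is the unit~$j$, and the other coefficients map to the maximal ideal $(a,b)$.
\end{proof}

Reducing modulo~$a$ shows that $X_k\ne 0$, so $[p^k](t)$ is not a zero divisor in $\pi_*Y^{h\bT}$. The Gysin sequence for $BG_k\to B\bT$, together with the description of $\widetilde{EG_k}$ as the infinite representation sphere of a faithful character~\cite{GM95}, gives isomorphisms of $\pi_*\MU^{h\bT}$-modules
\begin{equation}\label{eq:tate}
\pi_*Y^{hG_k}\cong\pi_*Y^{h\bT}/[p^k](t),\qquad\pi_*Y^{tG_k}\cong\pi_*Y^{h\bT}[t^{-1}]/[p^k](t).
\end{equation}
We regard both as graded commutative rings by means of these formulas.

\subsection{Points of exact order $p^k$}
The representation $2\brho_k$ is the sum of the nontrivial complex characters of~$G_k$. Its Euler class is
\[
e_k=\prod_{j=1}^{p^k-1}[j](t).
\]

\begin{prop}\label{prop:valuation}
For each $k\ge 1$, there is a function~$\nu_k$ from the homogeneous elements of $\pi_*Y^{tG_k}$ to $\{0,1,2,\ldots,\infty\}$ such that $\nu_k(yz)=\nu_k(y)+\nu_k(z)$ and
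\[
\nu_k(v_{n+1})=1,\qquad k\le\nu_k(v_n)<\infty,\qquad\nu_k(e_k)\le\nu_k(v_n).
\]
\end{prop}
\begin{proof}
Let
\[
\mathcal{O}_k=\f_p[[a,b]]\big/\big(u_{k-1}a+u_{k-1}'\,b\,X_{k-1}^{pq-q}\big).
\]
The displayed relation and~$b$ generate the maximal ideal of $\f_p[[a,b]]$. Hence $\mathcal{O}_k$ is a discrete valuation ring with uniformizer~$b$. By Lemma~\ref{lem:pseries}, $X_k=0$ in~$\mathcal{O}_k$. In view of~\eqref{eq:tate}, we may define $\nu_k(z)$ to be the valuation of~$\bar{z}$ in~$\mathcal{O}_k$. Then $\nu_k(v_{n+1})=1$.

Let $w_i$ be the valuation of~$X_i$ in~$\mathcal{O}_k$, so that $w_0=0$. The defining relation gives
\begin{equation}\label{eq:vala}
\nu_k(v_n)=1+(pq-q)w_{k-1}.
\end{equation}
Suppose that $i<k-1$ and that $w_i$ is finite. Lemma~\ref{lem:pseries} shows that $w_{k-1}>w_i$. By~\eqref{eq:vala}, the term $u_ia$ has strictly larger valuation than $u_i'bX_i^{pq-q}$. Applying Lemma~\ref{lem:pseries} again gives
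\[
w_{i+1}=pq\,w_i+1 .
\]
By induction, $w_{k-1}$ is finite and at least $k-1$. Thus $k\le\nu_k(v_n)<\infty$.

The recursion also gives $w_i\le(pq)^{-(k-1-i)}w_{k-1}$. Exactly $(p-1)p^{k-1-i}$ of the integers $1,\ldots,p^k-1$ have $p$-adic valuation~$i$. Since $q\ge 2$,
\[
\nu_k(e_k)=\sum_{i=0}^{k-1}(p-1)p^{k-1-i}w_i\le(p-1)w_{k-1}\sum_{j\ge 0}q^{-j}\le(pq-q)w_{k-1}\le\nu_k(v_n).\qedhere
\]
\end{proof}

\section{Redshift}\label{Sec:Main}
We now combine the lifts of Section~\ref{Sec:THH} with the valuations of Section~\ref{Sec:Tate}. We prove Theorem~\ref{thmB} in Section~\ref{SS:detection} and Theorem~\ref{thmA} in Section~\ref{SS:K}. Section~\ref{SS:sharp} shows that the dimension hypothesis is needed.

\subsection{Detection in topological periodic cyclic homology}\label{SS:detection}
For a connective ring~$R$, the spectrum $\TC(R)$ is the $p$-completion of the limit of the genuine fixed points $\THH(R)^{G_k}$ along the restriction and Frobenius maps~\cite[Thm.~II.4.10]{NS18}. After $p$-completion, there are thus maps $\TC(R)\to\THH(R)^{G_k}$ with two properties. The composite to $\Phi^{G_k}\THH(R)\simeq\THH(R)$ is the canonical map. The composite to $\THH(R)^{tG_k}$ agrees with $\TC(R)\to\TP(R)\to\THH(R)^{tG_k}$.

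\begin{thm}\label{thm:detection}
Let $R$ be a connective ring of finite Hochschild dimension at height~$n$. If $\xi\in K(n)_*\TC(R)$ has nonzero image in $K(n)_*\THH(R)$, then it has nonzero image in $K(n)_*L_{K(n+1)}\TP(R)$.
\end{thm}
\begin{proof}
Suppose not. Then $\xi$ comes from the fiber of $\TC(R)\to L_{K(n+1)}\TP(R)$, and hence from a finite spectrum~$W$ that maps to this fiber. The map $W\otimes\Sigma^{-1}\bS/p\to W$ is surjective in $K(n)$-homology, so we may assume that $W$ is killed by a power of~$p$. Let $F$ be the Spanier--Whitehead dual of~$W$. After tensoring with~$F$, we may ignore $p$-completions. We obtain a class
\[
x\in\pi_0(F\otimes\TC(R))
\]
that vanishes in $\pi_0L_{K(n+1)}(F\otimes\TP(R))$. Its image $x_0\in\pi_0(F\otimes\THH(R))$ is nonzero in $K(n)$-homology, because $W\to\THH(R)$ is nonzero in $K(n)$-homology.

Apply Proposition~\ref{prop:trace} to~$x_0$, and then Proposition~\ref{prop:lifting} with $U=\Sigma^{-fd}W\otimes P$. We obtain integers $c,f\ge 0$ and, for all $k\ge 1$, maps of genuine $G_k$-spectra
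\[
\Lambda_k\co F\otimes\THH(R)\longrightarrow\Sigma^{-fd}A_k\otimes P\otimes S^{2c\brho_k}
\]
whose geometric fixed points send $x_0$ to $1\otimes v_n^f$.

Let $x^{(k)}\in\pi_0^{G_k}(F\otimes\THH(R))$ be the image of~$x$, and let $\iota\co S^0\to S^{2\brho_k}$ be the inclusion of the fixed points. The class $1\otimes v_n^f$ is also defined in $\pi_*^{G_k}(A_k\otimes P)$, by means of the unit of~$A_k$. The equivariant classes $\Lambda_k(x^{(k)})$ and $\iota^c(1\otimes v_n^f)$ have the same geometric fixed points. Since $\widetilde{E\cP}=S^{\infty\brho_k}$, they agree after multiplication by a power of~$\iota$.

Now compose with the map of Borel $G_k$-spectra $\THH(B)\otimes P\to Y$, and pass to Tate constructions. Let
\[
Z_k=\Sigma^{-fd}(Y\otimes S^{2c\brho_k})^{tG_k},
\]
and let $z_k\in\pi_0Z_k$ be the image of~$x^{(k)}$. The Thom isomorphism identifies the $\MU$-module~$Z_k$ with a shift of $Y^{tG_k}$, and it identifies $\iota$ with multiplication by~$e_k$. Therefore $e_k^s\,z_k=e_k^{s+c}v_n^f$ for some~$s$, which may depend on~$k$. As $\nu_k(e_k)$ is finite, Proposition~\ref{prop:valuation} gives
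\begin{equation}\label{eq:upper}
\nu_k(z_k)=c\,\nu_k(e_k)+f\,\nu_k(v_n)\le(c+f)\,\nu_k(v_n).
\end{equation}

Let $Z=\prod_{k\ge 1}Z_k$. The class $z=(z_k)\in\pi_0Z$ is the image of~$x$ under a composite
\[
F\otimes\TC(R)\longrightarrow F\otimes\TP(R)\longrightarrow Z,
\]
so it vanishes in $\pi_0L_{K(n+1)}Z$. Put $j=c+f+1$, and consider the $\MU$-module $Z'=(Z/v_n^j)[v_{n+1}^{-1}]$. Since $P$ is a finite $\MU$-module, $Z$ has the form $Z_0\otimes_{\MU}P$ for an $\MU$-module~$Z_0$. So $Z'$ is a finite extension of modules over the homotopy ring spectrum $v_{n+1}^{-1}\MU/I_{n+1}$. That ring is Bousfield equivalent to $K(n+1)$~\cite[Thm.~2.1]{Rav84}, so $Z'$ is $K(n+1)$-local. Hence $z$ vanishes in~$\pi_0Z'$.

It follows that $v_{n+1}^mz\in v_n^j\pi_*Z$ for some integer~$m$. Projecting to the $k$-th factor gives
\[
m+\nu_k(z_k)\ge(c+f+1)\,\nu_k(v_n).
\]
With~\eqref{eq:upper}, this gives $m\ge\nu_k(v_n)\ge k$ for every~$k$, a contradiction.
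\end{proof}

The last assertion of Theorem~\ref{thmB} follows by applying $L_{K(n+1)}$ to the maps
\[
\K(R)\longrightarrow\TC(R)\longrightarrow\TC^-(R)\longrightarrow\TP(R).
\]

\subsection{Algebraic K-theory}\label{SS:K}
To treat the polynomial ring, we need K-theory classes with prescribed trace. These exist in the stable range, and a $v_n$ self-map moves them out of it.

\begin{lem}\label{lem:NK}
Let $R$ be a connective ring with $K(n)_*\THH(R)\ne 0$. Then the Dennis trace $\NK(R)\to\THH(R[x])$ is nonzero in $K(n)$-homology.
\end{lem}
\begin{proof}
For a spectrum~$U$, let $X(U)$ and $\widetilde{\K}(U)$ be the fibers of the maps induced by $R\otimes\Free(U)\to R$ on $\THH$ and on K-theory. Thus $\widetilde{\K}(\bS)=\NK(R)$. There is a standard $\bT$-equivariant splitting, natural in~$U$,
\[
X(U)\simeq\bigoplus_{m\ge 1}X_m(U),\qquad X_m(U)=\THH(R)\otimes(\bT_+\otimes U^{\otimes m})_{hC_m};
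\]
see for example~\cite[Sec.~3]{Mat21}. The summand $X_1(U)$ is induced from the trivial group. Hence $X_1(U)^{tC_p}=0$, and
\[
\Sigma\THH(R)\otimes U\simeq X_1(U)^{h\bT}\longrightarrow X_1(U)
\]
is a split monomorphism of spectra, natural in~$U$.

Suppose that $U$ is $b$-connective, with $b\ge 1$, and killed by a power of~$p$. Since $X_1(U)^{tC_p}=0$, the projection $X(U)\to X_1(U)$ is a map of $p$-typical cyclotomic spectra, and $\TC(X_1(U))\simeq X_1(U)^{h\bT}$. The fiber of the projection is $2b$-connective. The functor $\TC$ lowers connectivity by at most one~\cite[Lem.~2.5]{CMM21}, so
\begin{equation}\label{eq:stable}
\TC(X(U))\longrightarrow\Sigma\THH(R)\otimes U
\end{equation}
has $2b$-connective cofiber. Moreover, $\widetilde{\K}(U)\to\TC(X(U))$ is a $p$-adic equivalence by the Dundas--Goodwillie--McCarthy theorem~\cite{DGM12}.

Choose a finite spectrum~$W$ and a map $W\to\THH(R)$ that is nonzero in $K(n)$-homology. Choose a finite spectrum~$V$ of type~$n$ and a map $\epsilon\co V\to\bS$ that is nonzero in $K(n)$-homology, such as the evaluation map of a type~$n$ complex. Let $v\co\Sigma^\delta V\to V$ be a $v_n$ self-map, with $\delta>0$~\cite{HS98}. Put $U=\Sigma^{j\delta}V$. For large~$j$, the cells of $\Sigma W\otimes U$ lie below twice the connectivity of~$U$. So the map $\Sigma W\otimes U\to\Sigma\THH(R)\otimes U$ lifts through~\eqref{eq:stable}.

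Now use naturality for $\epsilon v^j\co U\to\bS$. By the K\"unneth isomorphism, the composite
\[
\Sigma W\otimes U\longrightarrow\Sigma\THH(R)\otimes U\longrightarrow\Sigma\THH(R)\longrightarrow X_1(\bS)
\]
is nonzero in $K(n)$-homology. By the lift just constructed, its image is contained in the image of
\[
K(n)_*\widetilde{\K}(U)\longrightarrow K(n)_*\NK(R)\longrightarrow K(n)_*X(\bS)\longrightarrow K(n)_*X_1(\bS).\qedhere
\]
\end{proof}

\begin{thm}\label{thm:redshift}
Let $R$ be a ring of finite Hochschild dimension at height~$n$.
\begin{enumerate}
\item If the rank of a perfect $R$-module~$L$ is nonzero in $K(n)_0\THH(R)$, then $[L]$ is nonzero in $K(n)_0L_{K(n+1)}\K(R)$. In particular, $K(n+1)_*\K(R)\ne 0$.
\item If $K(n)_*\THH(R)\ne 0$, then $K(n)_*L_{K(n+1)}\NK(R)\ne 0$. In particular, $K(n+1)_*\NK(R)\ne 0$.
\end{enumerate}
If $R$ has height~$n$, then $\K(R)$ in the first case, and $\K(R[x])$ in the second, has height exactly $n+1$.
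\end{thm}
\begin{proof}
For (1), the module $L\oplus R\oplus\Sigma R$ is a compact generator with the same K-theory class as~$L$. By Morita invariance and Lemma~\ref{lem:closure}, we may replace~$R$ by its endomorphism ring and assume that $L=R$. The map $\tau_{\ge 0}R\to R$ induces a $K(n)$-equivalence on $\THH$ and, by purity, a $K(n+1)$-equivalence on K-theory. By Lemma~\ref{lem:closure}, we may therefore assume that $R$ is connective. Now apply Theorem~\ref{thm:detection} to the image of~$[R]$ in $K(n)_0\TC(R)$.

For (2), we may again assume that $R$ is connective, by purity for $R$ and for~$R[x]$. The ring $R[x]=R\otimes\Free(\bS)$ has finite Hochschild dimension at height~$n$ by Lemma~\ref{lem:closure} and Proposition~\ref{prop:examples}. Lemma~\ref{lem:NK} gives a class in $K(n)_*\NK(R)$ with nonzero trace. By Theorem~\ref{thm:detection}, its image in $K(n)_*L_{K(n+1)}\TP(R[x])$ is nonzero. Hence so is its image in $K(n)_*L_{K(n+1)}\NK(R)$.

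The last claim follows from the upper bound recalled in Section~\ref{conventions}.
\end{proof}

\begin{cor}\label{cor:E2}
Let $S$ be an $\bE_2$~ring spectrum. Suppose that some $\bE_1$-$S$-algebra~$R$ has finite Hochschild dimension at height~$n$ and satisfies $K(n)_*\THH(R)\ne 0$. Then $K(n+1)_*\K(S)\ne 0$.
\end{cor}
\begin{proof}
The spectrum $\K(R[x])$ is a module over~$\K(S)$, and it is not $K(n+1)$-acyclic.
\end{proof}

In low dimensions, both hypotheses of Theorem~\ref{thm:redshift}(1) can be read off from the graded ring $K(n)_*R$.

\begin{cor}
Let $p$ be odd, and give $K(n)$ its homotopy commutative product. Suppose that $K(n)_*R$ is concentrated in even degrees, has Hochschild dimension at most two over~$K(n)_*$, and that $1\in K(n)_*R$ is not a sum of commutators. Then $K(n+1)_*\K(R)\ne 0$.
\end{cor}
\begin{proof}
The product on $K(n)$ refines to an $\bE_1$~structure~\cite{Ang08}, so Proposition~\ref{prop:examples}(d) applies. The B\"okstedt spectral sequence
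\[
\HH_*^{K(n)_*}(K(n)_*R)\Longrightarrow K(n)_*\THH(R)
\]
is concentrated in columns $0$, $1$, and~$2$, and in even internal degrees. It therefore collapses, and the unit is nonzero in $K(n)_0\THH(R)$.
\end{proof}

\subsection{A counterexample in infinite dimension}\label{SS:sharp}

\begin{prop}\label{prop:sharp}
There is a ring~$R$ of height~$n$ such that the unit is nonzero in $K(n)_0\THH(R)$, but $K(n+1)_*\K(R\otimes R')=0$ for every ring~$R'$.
\end{prop}
\begin{proof}
By a theorem of Ramzi--Sosnilo--Winges~\cite{RSW25}, every localizing motive is the motive of a small idempotent complete stable $\infty$-category. Choose such a category~$\mathcal{C}$ whose motive is the tensor product of $K(n)$ with the unit motive. Both $\K$ and $\THH$ induce colimit preserving functors on motives~\cite{BGT13}. So the Dennis trace of~$\mathcal{C}$ is the map
\[
K(n)\otimes\K(\bS)\longrightarrow K(n)\otimes\THH(\bS)=K(n).
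\]
Let $L\in\mathcal{C}$ represent the class $1\otimes 1\in\K_0(\mathcal{C})$. Its trace is nonzero in $K(n)_0\THH(\mathcal{C})$, whereas $K(n+1)_*\K(\mathcal{C})=0$.

K-theory commutes with filtered colimits. So there is an object~$L'$ such that $[L]$ already vanishes in the $K(n+1)$-homology of the K-theory of the thick subcategory generated by $L$ and~$L'$. Let $Q=\End(L\oplus L'\oplus\Sigma L')$. The class~$[Q]$ corresponds to~$[L]$. Hence it is zero in $K(n+1)_0\K(Q)$, and the unit is nonzero in $K(n)_0\THH(Q)$.

Let $R=B\otimes\colim_mQ^{\otimes m}$, where the transition maps insert the unit. By the K\"unneth isomorphism and Lemma~\ref{lem:etale}, the unit is nonzero in $K(n)_0\THH(R)$. In particular $K(n)_*R\ne 0$, and $R$ has height~$n$ because it is a $B$-module. For any ring~$S$, the map $\K(S)\to\K(S\otimes Q)$ factors as
\[
\K(S)\xrightarrow{\ \mathrm{id}\otimes[Q]\ }\K(S)\otimes\K(Q)\longrightarrow\K(S\otimes Q),
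\]
so it is zero in $K(n+1)$-homology. Thus $K(n+1)_*\K(R\otimes R')$ is a colimit along zero maps.
\end{proof}

\begin{rem}\label{rem:no-comparison}
Write the ring~$Q$ above as a filtered colimit of finitely presented rings~$Q_i$. The unit is nonzero in every $K(n)_0\THH(Q_i)$, so $K(n+1)_*\K(Q_i)\ne 0$ by Theorem~\ref{thm:redshift}. For large~$i$, however, $[Q_i]$ is zero in $K(n+1)_0\K(Q_i)$. Such a ring has no map to an $\bE_2$~ring spectrum~$S$ with $K(n+1)_*\K(S)\ne 0$, since $[Q_i]$ would map to the unit of the nonzero ring $K(n+1)_*\K(S)$. So Theorem~\ref{thmA}(1) cannot be deduced by mapping~$R$ to a more commutative ring. This also shows that $K(n)_0L_{K(n+1)}\K(R)$ cannot be replaced by $K(n+1)_0\K(R)$ in the statement about~$[L]$ in Theorem~\ref{thm:redshift}(1).
\end{rem}

\begin{thebibliography}{ABGHLM18}

\bibitem[ABG18]{ABG18}
M.~Ando, A.~J. Blumberg, and D.~Gepner.
\newblock Parametrized spectra, multiplicative Thom spectra and the twisted Umkehr map.
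\newblock {\em Geom. Topol.}, 22(7):3761--3825, 2018.

\bibitem[ABGHLM18]{ABGHLM18}
V.~Angeltveit, A.~J. Blumberg, T.~Gerhardt, M.~A. Hill, T.~Lawson, and M.~A. Mandell.
\newblock Topological cyclic homology via the norm.
\newblock {\em Doc. Math.}, 23:2101--2163, 2018.

\bibitem[ABM22]{ABM22}
C.~Ausoni, H.~\"O. Bay{\i}nd{\i}r, and T.~Moulinos.
\newblock Adjunction of roots, algebraic K-theory and chromatic redshift.
\newblock arXiv:2211.16929, 2022.

\bibitem[AKHW24]{AKHW24}
G.~Angelini-Knoll, J.~Hahn, and D.~Wilson.
\newblock Syntomic cohomology of Morava K-theory.
\newblock arXiv:2410.07048, 2024.

\bibitem[AKQ25]{AKQ25}
G.~Angelini-Knoll and J.~D. Quigley.
\newblock A homological approach to chromatic complexity of algebraic K-theory.
\newblock {\em J. Pure Appl. Algebra}, 229:108027, 2025.

\bibitem[Ang08]{Ang08}
V.~Angeltveit.
\newblock Topological Hochschild homology and cohomology of $A_\infty$ ring spectra.
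\newblock {\em Geom. Topol.}, 12(2):987--1032, 2008.

\bibitem[AR08]{AR08}
C.~Ausoni and J.~Rognes.
\newblock The chromatic red-shift in algebraic K-theory.
\newblock {\em Enseign. Math.}, 54(2):13--15, 2008.

\bibitem[AR12]{AR12}
C.~Ausoni and J.~Rognes.
\newblock Algebraic K-theory of the first Morava K-theory.
\newblock {\em J. Eur. Math. Soc.}, 14(4):1041--1079, 2012.

\bibitem[BGT13]{BGT13}
A.~J. Blumberg, D.~Gepner, and G.~Tabuada.
\newblock A universal characterization of higher algebraic K-theory.
\newblock {\em Geom. Topol.}, 17(2):733--838, 2013.

\bibitem[BHLS23]{BHLS23}
R.~Burklund, J.~Hahn, I.~Levy, and T.~M. Schlank.
\newblock K-theoretic counterexamples to Ravenel's telescope conjecture.
\newblock arXiv:2310.17459, 2023.

\bibitem[BSY22]{BSY22}
R.~Burklund, T.~M. Schlank, and A.~Yuan.
\newblock The chromatic Nullstellensatz.
\newblock arXiv:2207.09929, 2022.

\bibitem[CLMPZ20]{CLMPZ20}
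J.~A. Campbell, J.~A. Lind, C.~Malkiewich, K.~Ponto, and I.~Zakharevich.
\newblock K-theory of endomorphisms, the TR-trace, and zeta functions.
\newblock arXiv:2005.04334, 2020.

\bibitem[CMM21]{CMM21}
D.~Clausen, A.~Mathew, and M.~Morrow.
\newblock K-theory and topological cyclic homology of henselian pairs.
\newblock {\em J. Amer. Math. Soc.}, 34(2):411--473, 2021.

\bibitem[CMNN24]{CMNN24}
D.~Clausen, A.~Mathew, N.~Naumann, and J.~Noel.
\newblock Descent and vanishing in chromatic algebraic K-theory via group actions.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 57, 2024.

\bibitem[DGM12]{DGM12}
B.~I. Dundas, T.~G. Goodwillie, and R.~McCarthy.
\newblock {\em The local structure of algebraic K-theory}.
\newblock Springer, 2012.

\bibitem[DMPSW19]{DMPSW19}
E.~Dotto, C.~Malkiewich, I.~Patchkoria, S.~Sagave, and C.~Woo.
\newblock Comparing cyclotomic structures on different models for topological Hochschild homology.
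\newblock {\em J. Topol.}, 12(4):1146--1173, 2019.

\bibitem[GM95]{GM95}
J.~P.~C. Greenlees and J.~P. May.
\newblock Generalized Tate cohomology.
\newblock {\em Mem. Amer. Math. Soc.}, 113(543), 1995.

\bibitem[GS96]{GS96}
J.~P.~C. Greenlees and H.~Sadofsky.
\newblock The Tate spectrum of $v_n$-periodic complex oriented theories.
\newblock {\em Math. Z.}, 222(3):391--405, 1996.

\bibitem[Hah16]{Hah16}
J.~Hahn.
\newblock On the Bousfield classes of $H_\infty$-ring spectra.
\newblock arXiv:1612.04386, 2016.

\bibitem[HHR16]{HHR16}
M.~A. Hill, M.~J. Hopkins, and D.~C. Ravenel.
\newblock On the nonexistence of elements of Kervaire invariant one.
\newblock {\em Ann. of Math. (2)}, 184(1):1--262, 2016.

\bibitem[HKR00]{HKR00}
M.~J. Hopkins, N.~J. Kuhn, and D.~C. Ravenel.
\newblock Generalized group characters and complex oriented cohomology theories.
\newblock {\em J. Amer. Math. Soc.}, 13(3):553--594, 2000.

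\bibitem[HS98]{HS98}
M.~J. Hopkins and J.~H. Smith.
\newblock Nilpotence and stable homotopy theory II.
\newblock {\em Ann. of Math. (2)}, 148(1):1--49, 1998.

\bibitem[HW22]{HW22}
J.~Hahn and D.~Wilson.
\newblock Redshift and multiplication for truncated Brown--Peterson spectra.
\newblock {\em Ann. of Math. (2)}, 196(3):1277--1351, 2022.

\bibitem[LM12]{LM12}
A.~Lindenstrauss and R.~McCarthy.
\newblock On the Taylor tower of relative K-theory.
\newblock {\em Geom. Topol.}, 16(2):685--750, 2012.

\bibitem[LMMT24]{LMMT24}
M.~Land, A.~Mathew, L.~Meier, and G.~Tamme.
\newblock Purity in chromatically localized algebraic K-theory.
\newblock {\em J. Amer. Math. Soc.}, 37(4):1011--1040, 2024.

\bibitem[Lur17]{Lur17}
J.~Lurie.
\newblock {\em Higher algebra}.
\newblock 2017.

\bibitem[Mat21]{Mat21}
A.~Mathew.
\newblock On $K(1)$-local TR.
\newblock {\em Compos. Math.}, 157(5):1079--1119, 2021.

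\bibitem[MS93]{MS93}
J.~E. McClure and R.~E. Staffeldt.
\newblock On the topological Hochschild homology of $bu$, I.
\newblock {\em Amer. J. Math.}, 115(1):1--45, 1993.

\bibitem[NS18]{NS18}
T.~Nikolaus and P.~Scholze.
\newblock On topological cyclic homology.
\newblock {\em Acta Math.}, 221(2):203--409, 2018.

\bibitem[PV19]{PV19}
A.~Petrov and V.~Vologodsky.
\newblock On the periodic topological cyclic homology of a DG category in characteristic~$p$.
\newblock arXiv:1912.03246, 2019.

\bibitem[Ram26]{Ram26}
M.~Ramzi.
\newblock Chromatic noshift.
\newblock arXiv:2604.01863, 2026.

\bibitem[Rav84]{Rav84}
D.~C. Ravenel.
\newblock Localization with respect to certain periodic homology theories.
\newblock {\em Amer. J. Math.}, 106(2):351--414, 1984.

\bibitem[RSW25]{RSW25}
M.~Ramzi, V.~Sosnilo, and C.~Winges.
\newblock Every motive is the motive of a stable $\infty$-category.
\newblock arXiv:2503.11338, 2025.

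\bibitem[Str99]{Str99}
N.~P. Strickland.
\newblock Products on MU-modules.
\newblock {\em Trans. Amer. Math. Soc.}, 351(7):2569--2606, 1999.

\bibitem[Yua21]{Yua21}
A.~Yuan.
\newblock Examples of chromatic redshift in algebraic K-theory.
\newblock arXiv:2111.10837, 2021.

\end{thebibliography}
\end{document}
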